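\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\MCP}{\mathrm{MCP}}
\newcommand{\Mt}{\widetilde{M}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diam}{diam}

\title{Bochner rigidity for the measure contraction property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed Riemannian or sub-Riemannian manifold of dimension $n$ and rank $k$, whose universal cover satisfies the $\MCP(0,N)$ for some finite $N$. We prove that $b_1(M)\leq k$, and that $b_1(M)=n$ only for flat tori. If $b_1(M)=n-1$, the cover is a Euclidean space or a corank $1$ Carnot group with a left-invariant metric, and the best value of $N$ is $n$ or $n+2$ respectively. No bound on $N$ is assumed.

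As a consequence, we classify the closed aspherical $3$-manifolds whose universal cover satisfies some $\MCP(0,N)$.
\end{abstract}

\maketitle

\section{Summary of the results}

Let $(X,d)$ be a proper geodesic space with a Radon measure $\mu$ of full support. Geodesics are minimizing and have constant speed on $[0,1]$, and we write $e_t(\gamma)=\gamma(t)$.

\begin{definition}[Ohta \cite{Ohta}]\label{d:mcp}
The space $(X,d,\mu)$ satisfies the \emph{measure contraction property} $\MCP(0,N)$ if, for every $x\in X$ and every Borel set $\Omega$ with $0<\mu(\Omega)<+\infty$, there is a measure $\Pi$ on the geodesics issuing from $x$ such that
\begin{equation}\label{eq:mcp}
(e_1)_\#\Pi=\mu|_\Omega,\qquad t^N(e_t)_\#\Pi\leq\mu\quad\text{for all }t\in(0,1].
\end{equation}
The infimum of the admissible $N$ is the \emph{curvature exponent} $N_0(X)\in[1,+\infty]$.
\end{definition}

A complete Riemannian $n$-manifold has $N_0=n$ exactly when $\mathrm{Ric}\geq0$ \cite{Ohta}. The condition $N_0<+\infty$ is much weaker. It holds on every closed Riemannian manifold, by the Bishop inequality. It also holds on the Heisenberg group, both for the sub-Riemannian metric \cite{Juillet} and for the Riemannian one \cite{Rifford}. The latter contains lines and does not split, so the Cheeger--Gromoll theorem \cite{CG} is false under this condition. Further rigidity statements were disproved by Ketterer and Rajala \cite{KR}.

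\subsection{The problem}
Throughout the paper, $M$ is a closed connected $n$-manifold with a bracket-generating sub-Riemannian structure of rank $k\leq n$ and a smooth positive measure $\mu$. The Riemannian case $k=n$ is included. We lift these data to the universal cover $\Mt$.

If $\mathrm{Ric}\geq0$, Bochner's theorem \cite{Bochner} gives $b_1(M)\leq n$, with equality only for flat tori. There are versions of it for $\mathrm{RCD}(0,N)$ spaces \cite{GR,MMP}, but no structure with $k<n$ satisfies a curvature-dimension condition \cite{RS}. If $\Mt$ satisfies the $\MCP(0,N)$, volume growth gives $b_1(M)\leq N$, which says little when $N$ is large.

\begin{problem}
Do Bochner's bound and its equality case hold under the sole assumption that $N_0(\Mt)<+\infty$?
\end{problem}

The answer is yes. We also classify the next case $b_1(M)=n-1$, where non-flat examples first appear.

\subsection{The first Betti number}

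\begin{theorem}\label{t:betti}
Assume that $N_0(\Mt)<+\infty$, and let $b=b_1(M)$. Then
\[
b\leq k .
\]
More precisely, there are a flat torus $\R^b/\Lambda$ and a smooth submersion $p:M\to\R^b/\Lambda$ with connected fibers, such that the horizontal gradients of the components of $p$ are orthonormal and divergence free. If $b=n$, then $p$ is an isometry and $\mu$ is a constant multiple of the flat volume.
\end{theorem}

Thus the flat metrics are the only $\mathbb{Z}^n$-periodic structures on $\R^n$, Riemannian or sub-Riemannian, that satisfy some $\MCP(0,N)$ for a smooth periodic measure. This is a counterpart of the theorem of E.~Hopf and Burago--Ivanov \cite{BI} on tori without conjugate points.

\subsection{Corank 1 groups}
Given a skew-symmetric $m\times m$ matrix $B$, consider on $\R^m\times\R$ the Lebesgue measure and the vector fields
\begin{equation}\label{eq:model}
X_i=\partial_{x_i}-\frac12\sum_{j=1}^mB_{ij}x_j\,\partial_z\quad(1\leq i\leq m),\qquad Z=\partial_z .
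\end{equation}
They are left-invariant for a nilpotent group law. Let $G_B^{\mathrm R}$ be the Riemannian manifold with orthonormal frame $X_1,\dots,X_m,Z$. For $B\neq0$, let $G_B^{\mathrm{SR}}$ be the corank $1$ Carnot group with orthonormal frame $X_1,\dots,X_m$. Rizzi \cite{Rizzi} proved that $N_0(G_B^{\mathrm{SR}})=m+3$. The next result characterizes these groups by measure contraction.

\begin{theorem}\label{t:corank}
Let $b_1(M)=n-1$. If $k=n$, assume that $\mu$ is the Riemannian volume. The following are equivalent:
\begin{itemize}
\item[(i)] $N_0(\Mt)<+\infty$;
\item[(ii)] up to a constant factor in the measure, $\Mt$ is isomorphic to one of the spaces $G_B^{\mathrm R}$, $G_B^{\mathrm{SR}}$, with $m=n-1$.
\end{itemize}
In this case $N_0(\Mt)=n$ if $B=0$, and $N_0(\Mt)=n+2$ otherwise.
\end{theorem}

\begin{cor}\label{c:three}
Let $M$ be a closed aspherical $3$-manifold, either Riemannian with its volume, or sub-Riemannian of rank $2$ with a smooth measure. Then $N_0(\Mt)\in\{3,5,+\infty\}$. The value is $3$ if and only if $M$ is flat. It is $5$ if and only if $\Mt$ is the Heisenberg group with a left-invariant structure and a Haar measure.
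\end{cor}

\begin{example}
The range $b_1(M)\geq n-1$ is optimal. Let $M=S^2\times\T^{n-2}$, with an arbitrary Riemannian metric on $S^2$ and a flat one on the torus. Contraction in the factor $\R^{n-2}$ multiplies volumes by $t^{n-2}$, so $N_0(\Mt)\leq N_0(S^2)+n-2<+\infty$. Here $b_1(M)=n-2$, and $M$ need not be locally homogeneous.
\end{example}

\subsection{Periodic connections}
The main step in Theorem~\ref{t:corank} holds in any corank. Let $A=(A^1,\dots,A^r)$ be a smooth $\R^r$-valued $1$-form on $\R^m$, and set
\begin{equation}\label{eq:conn}
X_i=\partial_{x_i}+\sum_{a=1}^rA^a_i(x)\,\partial_{z_a},\qquad 1\leq i\leq m .
\end{equation}
We equip $\R^m\times\R^r$ with the Lebesgue measure and with one of two structures. The sub-Riemannian one has orthonormal frame $(X_i)$, which we then assume to be bracket-generating. The Riemannian one has orthonormal frame $(X_i,\partial_{z_a})$. Both are complete.

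\begin{theorem}\label{t:conn}
Assume that $dA$ is invariant under a lattice of translations of $\R^m$. If one of the two structures satisfies the $\MCP(0,N)$ for some $N$, then $dA$ has constant coefficients.
\end{theorem}

\begin{rmk}
In the sub-Riemannian case the converse holds, since Carnot groups of step $2$ have finite curvature exponent \cite{BR}. The same paper proves finiteness for compact analytic structures of step $2$. By Theorem~\ref{t:corank}, this property need not pass to the universal cover, even for arbitrarily small analytic perturbations of a Heisenberg nilmanifold. For another failure of measure contraction in step $2$, see \cite{RZ}.
\end{rmk}

\subsection{The method and its precedents}
Cheeger and Gromoll \cite{CG} obtain harmonic functions from the Laplacian comparison at large distance, and then apply the Bochner formula. We keep the first idea. In place of the second we use the Hamilton--Jacobi equation, which shows that the harmonic functions have gradient of constant length.

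Riemannian manifolds whose harmonic $1$-forms have constant length were studied by Nagy--Vernicos \cite{NV} and Bangert--Katz \cite{BK}. When $b_1=n-1$ they obtain a circle bundle over a flat torus, and Section~\ref{s:bundle} adapts this to our setting. That condition does not force the bundle to have constant curvature. To get further, we give the geodesics of length $T$ a vertical momentum $\lambda/T^2$. As $T\to\infty$, the oscillating part of the curvature becomes a periodic potential of size $\lambda$, while the Laplacian bound does not depend on $\lambda$. For large $\lambda$ these two facts are incompatible.

\subsection{Open problems}
We know of no printed conjecture stating the Problem above. It is the first case of a wider one, which we do not settle: to describe all closed aspherical $M$ with $N_0(\Mt)<+\infty$. When the fibers of $p$ have dimension at least $2$, their holonomy preserves volume but need not consist of translations, so Theorem~\ref{t:conn} does not apply. We also leave open the Finsler analogue of Theorem~\ref{t:betti}.

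\subsection*{Structure of the paper}
Section~\ref{s:prel} contains the Laplacian comparison for the Hopf--Lax semigroup. Theorems~\ref{t:betti}, \ref{t:conn} and \ref{t:corank} are proved in Sections~\ref{s:betti}, \ref{s:conn} and \ref{s:corank}, and Corollary~\ref{c:three} in Section~\ref{s:three}.

\section{Preliminaries}\label{s:prel}

In this section $X$ is a complete (sub-)Riemannian manifold with a smooth positive measure $\mu$, satisfying the $\MCP(0,N)$.

\subsection{Lipschitz functions}
We write $\nabla$ for the horizontal gradient, $\Delta=\dive_\mu\nabla$, and
\[
\lip u(y)=\limsup_{y'\to y}\frac{|u(y')-u(y)|}{d(y,y')}.
\]
Locally, $\mu$ is doubling and a Poincar\'e inequality holds \cite{Jerison,HK}. We use the following standard facts, see \cite[Section 11]{HK} and \cite[Theorem 6.1]{Cheeger}. If $u$ is locally Lipschitz for $d$, its distributional horizontal gradient is locally bounded, obeys the usual chain and lattice rules, and
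\begin{equation}\label{eq:lip}
|\nabla u|=\lip u\qquad\mu\text{-a.e.}
\end{equation}
Moreover, compactly supported Lipschitz functions can be approximated by smooth ones in the horizontal Sobolev norm. Hence a distributional inequality $\Delta u\leq c$ means that
\begin{equation}\label{eq:weak}
-\int\langle\nabla u,\nabla\varphi\rangle\,d\mu\leq c\int\varphi\,d\mu
\end{equation}
for all Lipschitz $\varphi\geq0$ with compact support.

\subsection{Laplacian comparison}
The argument for the next lemma is due to Gigli \cite{Gigli}. It needs no information on cut loci or abnormal geodesics.

\begin{lemma}\label{l:lap}
For every $x\in X$, the function $\psi=\frac12d(x,\cdot)^2$ satisfies $\Delta\psi\leq N$.
\end{lemma}

\begin{proof}
Fix a smooth $\varphi\geq0$ with compact support, a ball $\Omega$ containing the support, and $\Pi$ as in \eqref{eq:mcp}. Let $\gamma$ be a geodesic from $x$ to $y\neq x$, of length $\ell$. Since $\psi(y)-\psi(\gamma(t))=(1-t^2)\ell^2/2$, for $\varepsilon>0$ we have
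\[
\ell^2+\varepsilon\limsup_{t\to1}\frac{\varphi(y)-\varphi(\gamma(t))}{1-t}\leq\ell\,\lip(\psi+\varepsilon\varphi)(y).
\]
By \eqref{eq:lip}, $|\nabla\psi|(y)=\ell$ for a.e.\ $y$. Using \eqref{eq:lip} along a sequence $\varepsilon\to0$, we find that the $\limsup$ is at most $\langle\nabla\psi,\nabla\varphi\rangle(y)$ for $\Pi$-a.e.\ $\gamma$. The difference quotients are bounded, so Fatou's lemma and \eqref{eq:mcp} give
\[
\int\langle\nabla\psi,\nabla\varphi\rangle\,d\mu\geq\lim_{t\to1}\frac{1-t^{-N}}{1-t}\int\varphi\,d\mu=-N\int\varphi\,d\mu.\qedhere
\]
\end{proof}

\subsection{The Hopf--Lax semigroup}
Let $f$ be continuous, with
\begin{equation}\label{eq:growth}
f\geq-C-\frac{d(o,\cdot)^2}{4T_0}
\end{equation}
for some $o\in X$ and $C,T_0>0$. For $0<t<T_0$ set
\begin{equation}\label{eq:HL}
u_t(y)=\min_{x\in X}\Big(f(x)+\frac{d(x,y)^2}{2t}\Big).
\end{equation}
When $(t,y)$ varies in a compact set, the minimizers stay in a compact set. Thus $u$ is locally Lipschitz in $(t,y)$, and the largest distance $D(t,y)$ from $y$ to a minimizer is upper semicontinuous. Part (a) below is classical, see \cite{LV}.

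\begin{lemma}\label{l:HL}
With this notation:
\begin{itemize}
\item[(a)] $\lip u_t(y)=D(t,y)/t$, and for each $y$ we have $\partial_tu_t(y)=-\frac12(\lip u_t(y))^2$ for a.e.\ $t$;
\item[(b)] $\Delta u_t\leq N/t$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Use a minimizer for $y$ as a competitor for a nearby point $y'$, and conversely. This gives $\lip u_t(y)\leq D/t$. Moving from $y$ along a geodesic towards a farthest minimizer $x$ gives equality. The function $s\mapsto f(x)+D(t,y)^2/(2s)$ touches $s\mapsto u_s(y)$ from above at $s=t$. Hence the derivative of the latter, when it exists, is $-D^2/(2t^2)$.

(b) If $\Delta u\leq c$ and $\Delta v\leq c$, then $\Delta\min(u,v)\leq c$. Indeed, let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and let $\chi_\delta=\chi((v-u)/\delta)$. Test \eqref{eq:weak} for $u$ with $\varphi\chi_\delta$ and for $v$ with $\varphi(1-\chi_\delta)$, and add. The term containing $\chi'$ is non-negative and can be dropped. Then let $\delta\to0$.

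Locally, $u_t$ is a uniform limit of minima of finitely many functions $f(x_j)+d(x_j,\cdot)^2/(2t)$. We conclude by Lemma~\ref{l:lap}.
\end{proof}

\section{Proof of Theorem \ref{t:betti}}\label{s:betti}

Let $\Gamma=\pi_1(M)$ act on $\Mt$ by deck transformations.

\subsection{Step 1: Harmonic functions with prescribed periods}
Let $a:\Gamma\to\R$ be a homomorphism. By de Rham's theorem there is a smooth $h_0$ on $\Mt$ with $h_0\circ\gamma=h_0+a(\gamma)$ for all $\gamma\in\Gamma$. The function $\Delta h_0$ descends to $M$ and has zero mean. By the Poincar\'e inequality, $\Delta w=-\Delta h_0$ has a weak solution on $M$, unique up to a constant. It is smooth by H\"ormander's theorem \cite{Hormander}. Thus $h=h_0+w$ satisfies
\[
\Delta h=0,\qquad h\circ\gamma=h+a(\gamma).
\]
The field $\nabla h$ descends to $M$ and depends linearly on $a$. If it vanishes identically, then $h$ is constant by the bracket-generating condition, and $a=0$.

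\subsection{Step 2: The gradient has constant length}
The function $h$ is $L$-Lipschitz for some $L$. Define $u_t$ by \eqref{eq:HL} with $f=h$, for all $t>0$. Comparison with $x=y$ gives $D\leq2Lt$, so $u_t$ is $2L$-Lipschitz by Lemma~\ref{l:HL}(a).

Since $u_t$ has the same periods as $h$, the difference $w_t=u_t-h$ descends to $M$. Its oscillation is at most $C_0=3L\diam M$, and $\Delta w_t\leq N/t$ on $M$. Testing with $\varphi=\max w_t-w_t$, we get
\begin{equation}\label{eq:energy}
\int_M|\nabla u_t-\nabla h|^2\,d\mu\leq\frac{NC_0\,\mu(M)}{t}.
\end{equation}
By Lemma~\ref{l:HL}(a),
\[
\frac{w_T-w_{2T}}{T}=\frac1{2T}\int_T^{2T}(\lip u_t)^2\,dt .
\]
By \eqref{eq:lip} and \eqref{eq:energy}, the right-hand side tends to $\frac12|\nabla h|^2$ in $L^1(M)$ as $T\to\infty$. The left-hand side has oscillation at most $2C_0/T$. Therefore $|\nabla h|$ is constant.

\subsection{Step 3: The fibration}
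By polarization, the gradients of any two functions from Step 1 have constant scalar product. This defines a scalar product on $\mathrm{Hom}(\Gamma,\R)$. An orthonormal basis gives harmonic functions $h_1,\dots,h_b$ whose gradients $X_i=\nabla h_i$ satisfy
\begin{equation}\label{eq:frame}
X_ih_j=\langle X_i,X_j\rangle=\delta_{ij},\qquad\dive_\mu X_i=0 .
\end{equation}
In particular $b\leq k$.

The map $\pi=(h_1,\dots,h_b):\Mt\to\R^b$ is a submersion. It is equivariant for the period homomorphism $\Gamma\to\R^b$, whose image is a lattice $\Lambda$. Hence it descends to a submersion $p:M\to\R^b/\Lambda$.

Let $F=\pi^{-1}(0)$. For $x\in\R^b$, the field $\sum x_iX_i$ is complete, since it descends to $M$. By \eqref{eq:frame}, its time one flow translates $\pi$ by $x$. Thus
\begin{equation}\label{eq:triv}
\R^b\times F\to\Mt,\qquad(x,q)\mapsto e^{\sum x_iX_i}(q),
\end{equation}
is a diffeomorphism. It follows that $F$ is connected and simply connected. The fibers of $p$ are the images of those of $\pi$, so they are connected.

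If $b=n$, then $k=n$ and $p$ is a local isometry with connected fibers, that is an isometry. By \eqref{eq:frame}, the measure $p_\#\mu$ is translation invariant. \qed

\section{Proof of Theorem \ref{t:conn}}\label{s:conn}

We begin with an estimate on a flat torus. It says that a solution of a Hamilton--Jacobi equation whose Laplacian is bounded above cannot be driven for long by a strongly non-constant potential.

\begin{lemma}\label{l:torus}
Let $\T$ be a flat torus, let $U_+,U_-\subset\T$ be non-empty open sets, and let $N>0$. There is $C=C(\T,U_\pm,N)$ with the following property. Let $0<\delta\leq1$ and $\kappa>0$, and let $V$ be Lipschitz on $[1,1+\delta]\times\T$. Assume that $\Delta V(\tau,\cdot)\leq N$ for all $\tau$, and that
\[
\partial_\tau V+\tfrac12|\nabla V|^2=-P\quad\text{a.e.},
\]
where $P\geq\kappa$ on $[1,1+\delta]\times U_+$ and $P\leq0$ on $[1,1+\delta]\times U_-$. Then $\kappa\delta\leq C$.
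\end{lemma}

\begin{proof}
We integrate with respect to the Haar probability measure. Let $\underline V(\tau)=\min V(\tau,\cdot)$. The Green function $G$ of $\T$ is integrable and bounded below, and we normalize it so that $G\geq0$. Then $V-\int V=G*(-\Delta V)\geq-N\int G$. Evaluating at a minimum point,
\begin{equation}\label{eq:mean}
\int_\T\big(V(\tau,\cdot)-\underline V(\tau)\big)\leq C_1:=N\int_\T G .
\end{equation}
On $U_+$ we have $\partial_\tau V\leq-\kappa$. Averaging over $U_+$ and using \eqref{eq:mean} at $\tau=1$, we obtain
\begin{equation}\label{eq:down}
\underline V(1+\delta)\leq\underline V(1)+\frac{C_1}{|U_+|}-\kappa\delta .
\end{equation}

For a bound in the other direction, fix $\varphi\in C_c^\infty(U_-)$ with $\varphi\geq0$ and $\int\varphi=1$. Set $I(\tau)=\int\varphi\,e^{-V(\tau,\cdot)}$. By Jensen's inequality and \eqref{eq:mean},
\begin{equation}\label{eq:I}
e^{-C_2}e^{-\underline V}\leq I\leq e^{-\underline V},\qquad C_2=C_1\max\varphi .
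\end{equation}
Testing $\Delta V\leq N$ with $\varphi e^{-V}$ gives
\[
\int\varphi\,e^{-V}|\nabla V|^2\leq\int e^{-V}(\Delta\varphi+N\varphi).
\]
Since $P\leq0$ on the support of $\varphi$, for a.e.\ $\tau$ we have
\[
I'=\int\varphi\,e^{-V}\Big(\tfrac12|\nabla V|^2+P\Big)\leq\tfrac12\,e^{-\underline V}\int|\Delta\varphi+N\varphi|\leq C_3I .
\]
Thus $I(1+\delta)\leq e^{C_3}I(1)$, and \eqref{eq:I} yields $\underline V(1+\delta)\geq\underline V(1)-C_2-C_3$. Together with \eqref{eq:down}, this proves the lemma.
\end{proof}

We now prove the theorem by contradiction. Suppose that $dA^1$ is not constant. From here on we write $A=A^1$, $z=z_1$ and $\omega=dA$, and $\Lambda$ denotes a lattice of periods of $\omega$. A change of coordinates $z\mapsto z+g(x)$ preserves the Lebesgue measure and replaces $A$ with $A+dg$. So we may choose any primitive of $\omega$.

\subsection{Step 1: Choice of a direction and of a gauge}
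Some Fourier coefficient $\widehat\omega(q)$, with $q\neq0$ in the dual lattice, is non-zero. Since $\omega$ is closed, $\widehat\omega(q)=q\wedge\alpha$ for a complex covector $\alpha\notin\mathbb{C}q$. The vectors of $\Lambda$ annihilated by $q$ span $\ker q$. Hence there is $v\in\Lambda$ with $q(v)=0$ and $\alpha(v)\neq0$, so that $\iota_v\widehat\omega(q)\neq0$.

After a rotation, write $x=(s,y)\in\R\times\R^{m-1}$, with $v=(L,0)$ and $L>0$. Decompose $\omega=ds\wedge E+\omega'$, where $E$ and $\omega'$ involve only the differentials $dy_j$. The equation $d\omega=0$ reads
\[
\partial_s\omega'=d_yE,\qquad d_y\omega'=0 .
\]
It follows that
\[
\beta(y)=\frac1L\int_0^LE(s,y)\,ds
\]
is a closed $1$-form on $\R^{m-1}$. It is periodic under the projection $\Lambda'$ of $\Lambda$, which is a lattice because $v\in\Lambda$. It is not constant, since averaging in $s$ keeps the Fourier mode $q$ of $E$. Therefore $\beta=-d\Phi$, where
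\begin{equation}\label{eq:Phi}
\Phi(y)=c\cdot y+\Psi(y),
\end{equation}
$c\in\R^{m-1}$, and $\Psi$ is smooth, $\Lambda'$-periodic, non-constant and of mean zero.

As $\omega'$ is bounded, the Poincar\'e lemma gives a primitive $A_0'$ of $\omega'(0,\cdot)$ with $|A_0'(y)|\leq C|y|$. We take
\begin{equation}\label{eq:gauge}
A=\Phi(y)\,ds+A',\qquad A'(s,y)=A_0'(y)+\int_0^s\big(E(\sigma,y)-\beta(y)\big)\,d\sigma .
\end{equation}
Then $dA=\omega$. The integral in \eqref{eq:gauge} is $L$-periodic in $s$, hence bounded. So
\begin{equation}\label{eq:lin}
|\Phi(y)|+|A'(s,y)|\leq C(1+|y|).
\end{equation}

\subsection{Step 2: A scaling limit}
Fix $\lambda\geq1$. For large $T$ put $\varepsilon=\lambda/T^2$ and
\[
f=s+\varepsilon z+\frac\lambda T\,c\cdot y .
\]
By \eqref{eq:lin} we have $|z|\leq C(1+d(0,\cdot)^2)$, while $|x|\leq d(0,\cdot)$. Thus, for $T$ large, \eqref{eq:growth} holds with $T_0=3T$. Let $u_t$ be given by \eqref{eq:HL}, for $0<t\leq2T$.

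The quantity $d^2/(2t)$ is the infimum of $\frac12\int_0^t|\dot\gamma|^2$ over horizontal curves with the given endpoints. Along such a curve $\dot z=A(\dot x)+w$. Here $w=0$ in the sub-Riemannian case. In the Riemannian case $w$ is a free control of cost $w^2/2$, and minimizing in $w$ contributes $-\varepsilon^2t/2$. Hence
\[
u_t=s+\varepsilon z+U(t,s,y)+(\text{a function of }t),
\]
where
\[
U(t,s,y)=\inf\Big\{\frac\lambda T\,c\cdot y(0)+\int_0^t\Big(\tfrac12(\dot s-1)^2+\tfrac12|\dot y|^2-\varepsilon A(\dot x)\Big)\Big\},
\]
and the infimum is over all $H^1$ curves in $\R^m$ ending at $(s,y)$. The fields of the frame are divergence free, so $\Delta u_t=\Delta_xU+\varepsilon\dive A$, with Euclidean operators on the right. Set $W_T(\tau,s,y)=T\,U(\tau T,s,y)$ for $0<\tau\leq2$. Lemma~\ref{l:HL}(b) gives
\begin{equation}\label{eq:WT}
\Delta_xW_T(\tau,\cdot)+\frac\lambda T\dive A\leq\frac N\tau .
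\end{equation}

Divide time by $T$, call the new variable $\sigma\in[0,\tau]$, and write the first coordinate of the curve as $T\sigma+\eta(\sigma)$. With dots now denoting derivatives in $\sigma$, formula \eqref{eq:gauge} gives $W_T=\inf(S+R_T)$, where
\begin{align*}
S&=\lambda c\cdot y(0)+\int_0^\tau\Big(\tfrac12\dot\eta^2+\tfrac12|\dot y|^2-\lambda\Phi(y)\Big)d\sigma,\\
R_T&=-\frac\lambda T\int_0^\tau\big(\Phi(y)\dot\eta+A'(\dot y)\big)\,d\sigma .
\end{align*}
Let $K=\int_0^\tau(\dot\eta^2+|\dot y|^2)$, and let the endpoint satisfy $|y(\tau)|\leq\rho$. Then $|y(\sigma)|\leq\rho+\sqrt{2K}$. By \eqref{eq:lin},
\[
S\geq\frac K4-C,\qquad|R_T|\leq\frac{C(1+K)}T,
\]
with $C$ depending on $\lambda$ and $\rho$, but not on $T$ or $s$. Compare with the curve that has $K=0$. For large $T$, both $\inf S$ and $\inf(S+R_T)$ can then be computed among curves with $K\leq C'$, so they differ by $O(1/T)$.

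The best choice in $S$ is $\dot\eta=0$. Thus $W_T$ converges locally uniformly to
\[
W(\tau,y)=\inf_{y(\tau)=y}\Big\{\lambda c\cdot y(0)+\int_0^\tau\Big(\tfrac12|\dot y|^2-\lambda\Phi(y)\Big)d\sigma\Big\},
\]
which does not depend on $s$. Passing to the limit in \eqref{eq:WT}, we obtain, for every $\lambda\geq1$,
\begin{equation}\label{eq:W}
\Delta W(\tau,\cdot)\leq N\quad\text{on }\R^{m-1},\qquad1\leq\tau\leq2 .
\end{equation}

\subsection{Step 3: Removal of the linear term}
Let $a(\sigma)=-\frac\lambda2(\sigma-1)^2c$. Then $\dot a(0)=\lambda c$ and $\ddot a=-\lambda c$. Integration by parts gives
\[
\lambda c\cdot y(0)-\int_0^\tau\lambda c\cdot y\,d\sigma=\dot a(\tau)\cdot y(\tau)-\int_0^\tau\dot a\cdot\dot y\,d\sigma .
\]
Use \eqref{eq:Phi} and substitute $y(\sigma)=\zeta(\sigma)+a(\sigma)$. We find
\[
W(\tau,y)=\dot a(\tau)\cdot y-\frac12\int_0^\tau|\dot a|^2\,d\sigma+V\big(\tau,y-a(\tau)\big),
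\]
where
\[
V(\tau,\zeta)=\inf_{\zeta(\tau)=\zeta}\int_0^\tau\Big(\tfrac12|\dot\zeta|^2-\lambda\Psi\big(\zeta(\sigma)+a(\sigma)\big)\Big)d\sigma .
\]
The function $V(\tau,\cdot)$ descends to $\T=\R^{m-1}/\Lambda'$. By \eqref{eq:W}, it satisfies $\Delta V\leq N$ for $1\leq\tau\leq2$. It is the value function of a smooth mechanical Lagrangian on a torus. Hence it is locally Lipschitz, and
\[
\partial_\tau V+\tfrac12|\nabla V|^2=-\lambda\Psi\big(\zeta+a(\tau)\big)\quad\text{a.e.},
\]
see \cite[Chapter 6]{CS}.

\subsection{Step 4: Conclusion}
Since $\Psi$ takes both signs, there are $c_0>0$ and non-empty open sets $U_\pm\subset\T$ with $\pm\Psi\geq2c_0$ on $U_\pm$. Take $\delta=\lambda^{-2/3}$. On $[1,1+\delta]$ we have $|a|\leq\frac12|c|\lambda^{-1/3}$.

For large $\lambda$, the potential $P=\lambda\Psi(\zeta+a(\tau))$ therefore satisfies the assumptions of Lemma~\ref{l:torus}, with $\kappa=c_0\lambda$. We get $c_0\lambda^{1/3}\leq C(\T,U_\pm,N)$. The right-hand side does not depend on $\lambda$, which is a contradiction. \qed

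\section{Proof of Theorem \ref{t:corank}}\label{s:corank}

Set $m=n-1$.

\subsection{Step 1: Rigidity}\label{s:bundle}
Assume (i). Let $\pi=(x_1,\dots,x_m)$, $X_i$ and $\Lambda$ be as in Section~\ref{s:betti}. By \eqref{eq:triv}, the fibers of $\pi$ are lines and $\pi$ has a smooth section.

Orient $\Mt$, and let $\nu$ be the volume form of $\mu$. Let $Z$ be the vector field tangent to the fibers such that
\begin{equation}\label{eq:Z}
\nu(X_1,\dots,X_m,Z)=1 .
\end{equation}
Deck transformations preserve the $X_i$, and they preserve $Z$ up to sign. So $Z$ descends to a finite cover of $M$, and it is complete.

The functions $X_ix_j$ and $Zx_j$ are constant. Hence $[X_i,X_j]$ and $[X_i,Z]$ are pointwise multiples of $Z$. Differentiate \eqref{eq:Z} along $X_i$, which preserves $\nu$. The terms containing $[X_i,X_j]$ vanish, and we are left with $\nu(X_1,\dots,X_m,[X_i,Z])=0$. Thus
\[
[X_i,Z]=0 .
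\]

The flow of $Z$ is free and transitive on each fiber. Applying it to a section, we obtain global coordinates $(x,z)\in\R^m\times\R$ in which
\[
Z=\partial_z,\qquad X_i=\partial_{x_i}+A_i(x)\,\partial_z,\qquad\mu=dx\,dz .
\]
The form $\theta=dz-A$ is determined by $\theta(X_i)=0$ and $\theta(Z)=1$. Deck transformations therefore preserve it up to sign. Since $d\theta=-\pi^*dA$, the form $dA$ is periodic under $2\Lambda$.

If $k=m$, the $X_i$ are an orthonormal frame of the structure. If $k=n$, then $Z$ is orthogonal to the gradients $X_i=\nabla x_i$. Since $\mu$ is the Riemannian volume, \eqref{eq:Z} gives $|Z|=1$. In both cases Theorem~\ref{t:conn} applies with $r=1$, and the matrix $B_{ij}=\partial_iA_j-\partial_jA_i$ is constant. A change of coordinates $z\mapsto z+g(x)$ brings the frame to the form \eqref{eq:model}. If $k=m$, the bracket-generating condition forces $B\neq0$. This proves (ii).

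\subsection{Step 2: The exponents of the models}
Clearly $N_0(G_0^{\mathrm R})=n$. Let $B\neq0$. By \cite{Rizzi}, $N_0(G_B^{\mathrm{SR}})=m+3=n+2$. It remains to treat $G_B^{\mathrm R}$, which for $n=3$ is done in \cite{Rifford,Rizzi}.

Let $\pm i\alpha_1,\dots,\pm i\alpha_l$, with $0<\alpha_1\leq\dots\leq\alpha_l$, be the non-zero eigenvalues of $B$. Let $(\xi,\vartheta)\mapsto(x,z)$ be the exponential map of $G_B^{\mathrm{SR}}$ at the origin, defined on covectors $(\xi,\vartheta)\in\R^m\times\R$, and let $J$ be its Jacobian determinant. We use the following facts from \cite[Section 3]{Rizzi}:
\begin{itemize}
\item $J(t\xi,t\vartheta)\geq t^2J(\xi,\vartheta)\geq0$ for $|\vartheta|<2\pi/\alpha_l$ and $t\in[0,1]$;
\item $J(\xi,\pm2\pi/\alpha_l)=0$ and $J(\xi,0)=|B\xi|^2/12$;
\item $\displaystyle\det\frac{\partial x}{\partial\xi}=Q(\vartheta):=\prod_{j=1}^l\Big(\frac{\sin(\alpha_j\vartheta/2)}{\alpha_j\vartheta/2}\Big)^2$.
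\end{itemize}

The Hamiltonian of $G_B^{\mathrm R}$ is that of $G_B^{\mathrm{SR}}$ plus $\vartheta^2/2$, and $\vartheta$ is conserved. Its exponential map is therefore $(\xi,\vartheta)\mapsto(x,z+\vartheta)$, with Jacobian determinant
\[
J^{\mathrm R}(\xi,\vartheta)=J(\xi,\vartheta)+Q(\vartheta).
\]
By left-invariance and a change of variables, the $\MCP(0,N)$ is equivalent to
\begin{equation}\label{eq:jac}
t^nJ^{\mathrm R}(t\xi,t\vartheta)\geq t^NJ^{\mathrm R}(\xi,\vartheta)
\end{equation}
for all $t\in(0,1]$ and all $(\xi,\vartheta)$ in the injectivity domain.

Since $J^{\mathrm R}$ vanishes for $|\vartheta|=2\pi/\alpha_l$, this domain lies in $\{|\vartheta|<2\pi/\alpha_l\}$. There $Q(t\vartheta)\geq Q(\vartheta)$, so \eqref{eq:jac} holds with $N=n+2$.

Conversely, the geodesics with $\vartheta=0$ project isometrically onto straight lines of $\R^m$, so they minimize for all time. Hence every $(\xi,0)$ is in the injectivity domain. Letting $|B\xi|\to\infty$ in \eqref{eq:jac} gives $N\geq n+2$. This proves that (ii) implies (i), with the stated exponents. \qed

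\section{Proof of Corollary \ref{c:three}}\label{s:three}

Assume that $\Mt$ satisfies the $\MCP(0,N)$. Apply \eqref{eq:mcp} to a ball of radius $R\geq1$ centered at $x$, with $t=1/R$. The volume of this ball is at most $CR^N$, so $\pi_1(M)$ has polynomial growth. By Gromov's theorem \cite{Gromov}, a finite cover $M'$ of $M$ has nilpotent fundamental group.

Since $M'$ is closed and aspherical, this group is torsion free of Hirsch length $3$. It is thus $\mathbb{Z}^3$ or a lattice in the Heisenberg group, and $b_1(M')\in\{2,3\}$. We apply Theorem~\ref{t:betti} or Theorem~\ref{t:corank} to $M'$. It follows that $\Mt$ is Euclidean, or is $G_B^{\mathrm R}$ or $G_B^{\mathrm{SR}}$ with $m=2$ and $B\neq0$.

Every left-invariant Riemannian or bracket-generating rank $2$ structure on the Heisenberg group is isometric to one of these last models. Their exponents were computed in Section~\ref{s:corank}. \qed

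\end{document}
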